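\documentclass[12pt,a4paper,leqno]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newlist{conditions}{enumerate}{1}
\setlist[conditions]{label=\normalfont(\alph*)}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CB}{\mathbb{C}}
\newcommand{\HB}{\mathbb{H}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SB}{\mathbb{S}}
\newcommand{\PB}{\mathbb{P}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\RC}{\mathcal{R}}
\newcommand{\pr}{\operatorname{pr}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\title{\bf Regulous approximation of submanifolds and of sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

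\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a compact nonsingular real algebraic variety and let $k$ be a positive integer. We prove that a compact smooth submanifold of $X$ can be $\C^k$ approximated by submanifolds with $k$-regulous equations if and only if its bordism class is algebraic. In positive codimension, and under the corresponding bordism condition, a map from the submanifold into an arbitrary compact nonsingular variety can be made regulous at the same time. We also prove a regulous tight approximation theorem, over a base of any dimension, for fibrations with retract rational generic fiber and arbitrary degenerate fibers. Both results come from one lifting theorem. They have consequences for stratified-algebraic vector bundles.
\end{abstract}

\section{Introduction and main results}\label{sec-1}

Kucharz and Kurdyka \cite{KK2} compared stratified-algebraic and topological vector bundles by passing through maps into spheres. The hard step in that approach is to give an algebraic form to a fiber of such a map. In \cite{KK3} they reduced their main conjecture on maps into spheres to the \emph{Approximation Conjecture}, which goes back to the work of Nash, Tognoli, Akbulut and King. It asserts that a compact smooth submanifold with algebraic bordism class can be approximated by nonsingular Zariski locally closed subvarieties. We prove the regulous counterpart of this conjecture in every dimension and for every finite order of smoothness. The method also applies to sections of fibrations. The three theorems stated below are proved in Section~\ref{sec-3}.

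A \emph{real algebraic variety} is an affine real algebraic variety in the sense of \cite{BCR}, and we regard it as an algebraic subset of some $\R^n$. Nonsingular varieties and manifolds have pure dimension. Topological terms refer to the Euclidean topology unless the Zariski topology is named. A set is \emph{constructible} if it is a Boolean combination of Zariski closed sets.

A map defined on a constructible set $S$ is \emph{regulous}, or stratified-regular, if it is continuous and $S$ has a finite partition into Zariski locally closed subvarieties on each of which the map is regular. Regulous maps can be composed, and they pull constructible sets back to constructible sets. On a nonsingular variety they are the same as continuous rational maps \cite[Proposition~8]{KN}. A regulous map of class $\C^k$ on a nonsingular variety is called \emph{$k$-regulous} \cite{FHMM}. \emph{A positive integer $k$ is fixed throughout the paper.}

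Let $X$ be a compact nonsingular variety. A compact $\C^k$ submanifold $M$ of $X$ is a \emph{$k$-regulous submanifold} if it is the common zero set of finitely many $k$-regulous functions on $X$ whose differentials span the conormal space at each point of $M$. A map from $M$ into a variety $Y\subseteq\R^n$ is \emph{$k$-regulous} if it is the restriction of a $k$-regulous map $X\to\R^n$. An unoriented bordism class of $X$ is \emph{algebraic} if it is represented by a regular map from a compact nonsingular variety. A class in $H_*(X;\Z/2)$ is \emph{algebraic} if it is a sum of fundamental classes of Zariski closed subvarieties. The same word is used for its Poincar\'e dual.

\begin{theorem}\label{th-sub}
Let $X$ and $Y$ be compact nonsingular real algebraic varieties. Let $i\colon M\hookrightarrow X$ be the inclusion of a compact $\C^\infty$ submanifold with $\dim M<\dim X$, and let $f\colon M\to Y$ be a $\C^\infty$ map. The following conditions are equivalent:
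\begin{conditions}
\item The map $(i,f)\colon M\to X\times Y$ can be approximated in the $\C^k$ topology by maps $(e,g\circ e)$, where $e$ is a $\C^k$ embedding onto a $k$-regulous submanifold of $X$ and $g\colon e(M)\to Y$ is $k$-regulous.
\item The map $(i,f)$ is homotopic to such a map $(e,g\circ e)$.
\item The bordism class of $(i,f)$ is algebraic.
\end{conditions}
\end{theorem}

When $Y$ is a point, the theorem says that $M$ is a limit of $k$-regulous submanifolds exactly when its bordism class is algebraic. This is sharp with respect to $k$. For $k=\infty$ one would obtain nonsingular Zariski closed subvarieties. Benoist \cite{Be} showed that the bordism condition then suffices if $2\dim M<\dim X$, but not in general; see also \cite{Ba2}. Akbulut and King obtained nonsingular Zariski locally closed approximations in $\R^n$ and in $X\times\R$ \cite[Theorems~A and~F]{AK1}. We do not decide the Approximation Conjecture in its original form, since the Zariski closure of $e(M)$ may be singular at some points of $e(M)$.

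No rationality is required of $Y$. Hence the assumption $\dim M<\dim X$ is essential: every regulous map from a circle into an elliptic curve is constant.

We now turn to sections. Let $\pi\colon Y\to X$ be a regular map between compact nonsingular varieties, with $Y\subseteq\R^n$. Denote by $Y^\circ$ the Zariski open set where $\pi$ is a submersion, and by $Y^\circ_x$ its fiber over $x$. Every $\C^1$ section of $\pi$ takes values in $Y^\circ$. Let $\delta$ be a regular function on $X$, and put $A=\delta^{-1}(0)$. For $\C^k$ maps $s,t\colon X\to\R^n$, we write
\[
s\equiv t \pmod\delta
\]
if $s-t=\delta u$ for some $\C^k$ map $u$. We say that $s$ is \emph{regulous modulo $\delta$} if this holds for some $k$-regulous map $t\colon X\to\R^n$. There is no condition when $\delta=1$. When $\delta$ is a high power of an equation of $A$, congruent maps have the same $k$-jet along $A$.

A Zariski closed subset $D$ of $Y$ is \emph{thin over $X\setminus A$} if $D\cap Y^\circ_x$ is nowhere dense in $Y^\circ_x$ for every $x\in X\setminus A$. The next result also holds for arbitrary fibers.

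\begin{theorem}\label{th-contact}
With notation as above, let $D$ be thin over $X\setminus A$. Let $s$ be a $\C^k$ section of $\pi$ which is regulous modulo $\delta$ and whose class $s_*[X]\in H_*(Y;\Z/2)$ is algebraic. Then $s$ can be approximated in the $\C^k$ topology by semialgebraic sections $t\equiv s\pmod\delta$ such that the set $A\cup t^{-1}(D)$ is constructible and $t$ is regulous on it.
\end{theorem}

We say that $\pi$ is \emph{retract rational over $X\setminus A$} if there exist a set $D$ thin over $X\setminus A$, a Zariski open subset $O$ of some $X\times\R^p$, and regular maps
\[
\iota\colon Y\setminus D\to O,\qquad \rho\colon O\to Y,
\]
both commuting with the projections onto $X$, such that $\rho\circ\iota$ is the inclusion. Suppose that $X$ and $Y$ are irreducible and that the generic fiber of $\pi$ is retract rational over the field $\R(X)$, for instance rational. Then the condition holds as soon as $A$ contains a certain proper Zariski closed subset of $X$. Nothing is assumed about the fibers over $A$.

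\begin{theorem}\label{th-tight}
Let $\pi$ be retract rational over $X\setminus A$. For a $\C^k$ section $s$ of $\pi$ which is regulous modulo $\delta$, the following conditions are equivalent:
\begin{conditions}
\item The section $s$ can be approximated in the $\C^k$ topology by $k$-regulous sections congruent to $s$ modulo $\delta$.
\item The map $s$ is homotopic to a regulous map $X\to Y$.
\item The class $s_*[X]\in H_*(Y;\Z/2)$ is algebraic.
\end{conditions}
\end{theorem}

Approximation of sections with prescribed jets was studied over curves by Benoist and Wittenberg \cite{BW}, who call it tight approximation and also impose conditions at complex points. Rationally connected fibers over curves are treated in the recent preprints \cite{DGX,W}. Theorem~\ref{th-tight} allows a base of any dimension. Section~\ref{sec-4} shows that the hypothesis on $s$ along $A$ is needed even for approximation without interpolation, and that retract rationality cannot be weakened to unirationality.

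For a product, with $\delta=1$, we get the following.

\begin{corollary}\label{cor-maps}
Let $X$ and $V$ be compact nonsingular real algebraic varieties, with $V$ irreducible and retract rational. A $\C^k$ map $X\to V$ is a $\C^k$ limit of $k$-regulous maps if and only if the class of its graph in $H_*(X\times V;\Z/2)$ is algebraic. In particular, every regulous map $X\to V$ is homotopic to a $k$-regulous map.
\end{corollary}

Kucharz \cite[Theorem~1.2]{K2} proved that a map into a uniformly rational variety is a $\C^k$ limit of $k$-regulous maps once it is homotopic to one. Banecki \cite{Ba1} proved a similar statement for regular maps into uniformly retract rational varieties. Corollary~\ref{cor-maps} identifies the $k$-regulous homotopy classes and shows that they do not depend on $k$. In Section~\ref{sec-4} we apply it to the groups $\Gamma_\F(X)$ of \cite{KK2}.

The method can be described briefly. The Nash--Tognoli construction solves our problems on a variety $Z$ that maps bijectively onto $X$. The inverse bijection is not regulous, because real points share their images with nonreal points of $Z$. Along a subset of positive codimension, a generic perturbation confines this defect to a subset of smaller dimension. Such generic projections were used in \cite{AK1}. In Section~\ref{sec-2} we remove the remaining defect by induction, making all perturbations in an auxiliary torus so that the base stays fixed.

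\begin{notation}
The rings of $\C^k$ functions and of $k$-regulous functions on $X$ are denoted by $\C^k(X)$ and $\RC^k(X)$. We regard $\SB^1$ as the unit circle in $\CB$, and $\T^r=(\SB^1)^r$ as a group with identity $1$. The projection of a product onto the factor $X$ is denoted by $\pr$. For a subset $Z$ of such a product, $Z_x$ and $Z_A$ are the parts of $Z$ over $x\in X$ and over $A\subseteq X$. Homology and cohomology have coefficients in $\Z/2$.
\end{notation}

\section{Regulous versus semialgebraic maps}\label{sec-2}

In this section $X$ is a compact nonsingular variety. Every closed constructible subset $\Sigma$ of $X$ is the zero set of a function $\eta\in\RC^k(X)$, cf.\ \cite[Th\'eor\`eme~6.4]{FHMM}. We call $\eta$ an \emph{equation} of $\Sigma$. Derivatives are taken along a fixed finite family of regular vector fields spanning the tangent bundle of $X$. The \L{}ojasiewicz inequalities \cite[Section~2.6]{BCR} give two facts.
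\begin{enumerate}[label=(L\arabic*)]
\item A continuous semialgebraic function on $X$ that vanishes on $\Sigma$ is $O(|\eta|^\alpha)$ for some $\alpha\in(0,1]$.
\item If $u$ is a semialgebraic $\C^k$ function on $X\setminus\Sigma$, then its derivatives of order at most $k$ are $O(|\eta|^{-\beta})$ for some $\beta\geq0$.
\end{enumerate}
A $\C^k$ function on $X\setminus\Sigma$ whose derivatives of order at most $k$ are $O(\eta^2)$ extends by zero to a $\C^k$ function on $X$. This applies to $\eta^mu$ for $u$ as in (L2) and $m$ large.

A semialgebraic $\C^k$ function $f$ on $X$ is said to be \emph{formally regulous along $\Sigma$} if for every positive integer $m$ it can be written as
\begin{equation}\label{eq-formal}
f=g+\eta^mu,\qquad g\in\RC^k(X),\quad u\in\C^k(X).
\end{equation}
By (L2), this does not depend on the equation $\eta$. Such functions form a ring containing $\RC^k(X)$, and their restrictions to $\Sigma$ are regulous. Subtracting a polynomial from $u$, we can make $u$ in \eqref{eq-formal} as small as we wish in the $\C^k$ topology. The same terminology is used for maps into $\R^N$.

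We begin with a variant of the extension construction of Koll\'ar and Nowak \cite{KN}.

\begin{lemma}\label{lem-ext}
Let $f$ be a continuous semialgebraic function on $X$ whose restriction to a closed constructible set $\Sigma$ is regulous. Then $f|_\Sigma$ extends to a regulous function on $X$ which is of class $\C^k$ on $X\setminus\Sigma$.
\end{lemma}

\begin{proof}
We use induction on $\dim\Sigma$, the case $\Sigma=\varnothing$ being trivial. Choose a Zariski closed set $C$, with $\dim C<\dim\Sigma$, such that $\Sigma\setminus C$ is Zariski locally closed and $f$ is regular on it. Write $f=a/b$ on $\Sigma\setminus C$, where $a$ and $b$ are polynomials vanishing on $C$, and $b$ has no zero in $\Sigma\setminus C$. Let $g_0$ be an extension, as in the lemma, of the restriction of $f$ to $\Sigma_0=\Sigma\cap C$. With $\eta$ an equation of $\Sigma$, put
\[
g=g_0+\frac{b^{2m-1}(a-bg_0)}{b^{2m}+\eta^2}\ \text{ on } X\setminus\Sigma_0,
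\qquad g=g_0\ \text{ on }\Sigma_0.
\]
Then $g=f$ on $\Sigma$, and $g$ is of class $\C^k$ outside $\Sigma_0$. Only continuity at $\Sigma_0$ has to be checked. By (L1), $|a-bf|\leq c|\eta|^\alpha$ for some constant $c$. Since $|\eta|^\alpha|b|^{m(2-\alpha)}\leq b^{2m}+\eta^2$, we get
\[
|g-g_0|\leq|f-g_0|+c|b|^{\alpha m-1}.
\]
It suffices to take $m>1/\alpha$.
\end{proof}

The next lemma is a form of Hensel's lemma.

\begin{lemma}\label{lem-hensel}
Let $\theta\colon X\to\R^N$ be a semialgebraic $\C^k$ map. Let $F=(F_1,\dots,F_p)$ be a system of polynomials in $z=(z_1,\dots,z_N)$ with coefficients in $\RC^k(X)$. Assume that $F(x,\theta(x))=0$ and that $J(x)=\partial_zF(x,\theta(x))$ is injective for every $x\in X$. If $\theta$ is regulous on a closed constructible set $\Sigma$, then it is formally regulous along $\Sigma$.
\end{lemma}

\begin{proof}
The left inverse $(J^{\top}J)^{-1}J^{\top}$ of $J$ is continuous, semialgebraic, and regulous on $\Sigma$. By Lemma~\ref{lem-ext}, there are regulous maps $g_0$ and $P$ on $X$, of class $\C^k$ outside $\Sigma$, with $g_0=\theta$ and $PJ=I$ on $\Sigma$. Define regulous maps $g_j$ by
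\[
g_{j+1}(x)=g_j(x)-P(x)F(x,g_j(x)),
\]
and put $e_j=g_j-\theta$. Let $\mathcal A$ be the $\R$-algebra generated by the coefficients of $F$ and the entries of $\theta$, $P$ and $e_0$. Its elements are continuous, semialgebraic, and of class $\C^k$ outside $\Sigma$. Let $\mathfrak a\subseteq\mathcal A$ be the ideal generated by the entries of $e_0$ and of $I-PJ$. By Taylor's formula, $e_{j+1}-(I-PJ)e_j$ is a polynomial in $e_j$ over $\mathcal A$ with no terms of degree less than $2$. Hence the entries of $e_j$ lie in $\mathfrak a^{j+1}$.

Choose $\alpha$ as in (L1) for the listed generators of $\mathfrak a$, and $\beta$ as in (L2) for the listed generators of both $\mathfrak a$ and $\mathcal A$. Each entry of $e_j$ is a linear combination of products of generators, at least $j$ of which belong to $\mathfrak a$. In each term of a derivative of order at most $k$, at most $k$ factors are differentiated. Such a derivative of $e_j$ is therefore
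\[
O\bigl(|\eta|^{\alpha(j-k)-\beta k}\bigr).
\]
Given $m$, it follows that $e_j/\eta^m$ extends by zero to a $\C^k$ map when $j$ is large. Then $g_j=\theta+e_j$ is $k$-regulous, and \eqref{eq-formal} holds.
\end{proof}

Let $Z$ be a compact constructible subset of $X\times\R^N$ which is also a $\C^k$ submanifold. Let $\varphi$ be a regular map from the Zariski closure of $Z$ into $\T^r$, where $r\geq1$. We call the pair $(Z,\varphi)$ \emph{admissible} if:
\begin{enumerate}[label=(A\arabic*)]
\item the map $\Phi=(\pr,\varphi)\colon Z\to X\times\T^r$ is a $\C^k$ diffeomorphism;
\item there is a finite system $F$ of polynomials in $z$ with coefficients in $\RC^k(X)$, vanishing on $Z$, such that the kernel of $\partial_zF(x,z)$ is the tangent space to $Z_x$ at every $(x,z)\in Z$.
\end{enumerate}
By a \emph{parametrization} of $(Z,\varphi)$ we mean a $\C^k$ diffeomorphism $\theta\colon X\times\T^r\to Z$ such that $\Phi\circ\theta=(\pr,\psi)$ for some $k$-regulous map $\psi\colon X\times\T^r\to\T^r$. Parametrizations are semialgebraic, and $\Phi^{-1}$ is one of them.

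\begin{lemma}\label{lem-par}
If a parametrization is regulous on a closed constructible subset $\Sigma$ of $X\times\T^r$, then it is formally regulous along $\Sigma$.
\end{lemma}

\begin{proof}
Write $\varphi=p/q$, where $p$ is a polynomial map into $\R^{2r}$ and $q$ is a polynomial without zeros on $Z$. The $\R^N$-component of $\theta(x,\lambda)$ is a solution of
\[
F(x,z)=0,\qquad p(x,z)-q(x,z)\psi(x,\lambda)=0.
\]
By (A1) and (A2), the derivative of this system with respect to $z$ is injective there. Apply Lemma~\ref{lem-hensel} on $X\times\T^r$.
\end{proof}

Define a regular map $\gamma\colon\R^r\to\T^r$ by
\[
\gamma(t_1,\dots,t_r)=\Bigl(\frac{1+\sqrt{-1}\,t_j}{1-\sqrt{-1}\,t_j}\Bigr)_{1\leq j\leq r}.
\]
Let $\delta$ be a regular function on $X$ with zero set $A$. For a linear map $a\colon\R^N\to\R^r$, put
\[
\varphi_a(x,z)=\varphi(x,z)\,\gamma(\delta(x)a(z)),\qquad\Phi_a=(\pr,\varphi_a).
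\]
If $a$ is small, then $(Z,\varphi_a)$ is admissible. Moreover, $\Phi_a=\Phi$ on $Z_A$.

\begin{lemma}\label{lem-generic}
Let $S$ be a closed constructible set with $Z_A\subsetneq S\subseteq Z$ and $\dim S_x<r$ for all $x\in X\setminus A$. There are arbitrarily small linear maps $a$ with the following property. For some closed constructible set $S'$ satisfying
\[
Z_A\subseteq S'\subseteq S,\qquad\dim(S'\setminus Z_A)<\dim(S\setminus Z_A),
\]
the set $\Phi_a(S\setminus S')$ is constructible and $\Phi_a^{-1}$ is regulous on it.
\end{lemma}

\begin{proof}
Let $V$ be the Zariski closure of $S\setminus Z_A$, let $V_i$ be its irreducible components, and let $X_i$ be the Zariski closure of $\pr(V_i)$. Consider the fields
\[
K_i=\R(X_i)\otimes_\R\CB\subseteq L_i=\R(V_i)\otimes_\R\CB.
\]
A Zariski dense open subset of $V_i$ lies in $S\setminus Z_A$. Hence $\delta\neq0$ in $K_i$, and $L_i$ has transcendence degree at most $r-1$ over $K_i$. The components $\varphi_1,\dots,\varphi_r$ of $\varphi$ are nonzero elements of $L_i$.

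Fix $j$, and for each $i$ fix finitely many fields $E$ with $K_i\subseteq E\subsetneq L_i$. We claim that an arbitrarily small linear form $a_j$ can be chosen so that the $j$th component of $\varphi_a$ lies in none of these fields. The coordinates $z$ generate $L_i$ over $K_i$, so the real linear forms lying in a given $E$ form a proper subspace. Choose a form $l$ outside all these subspaces, and put $b=\sqrt{-1}\,\delta l$. Then $b$ lies in no $E$. The map
\[
t\longmapsto\varphi_j\,\frac{1+tb}{1-tb}
\]
is a M\"obius transformation over $L_i$. If it sent three real numbers into $E$, it would be defined over $E$, and its pole $1/b$ would be in $E$. Thus $a_j=tl$ has the required property for all but finitely many $t\in\R$. This proves the claim.

Choose $a_1,\dots,a_r$ successively, and denote the components of $\varphi_a$ by $\varphi'_j$. For $j<r$, avoid the algebraic closure of $K_i(\varphi'_1,\dots,\varphi'_{j-1})$ in $L_i$ whenever it differs from $L_i$. Then $L_i$ is a finite extension of $K_i(\varphi'_1,\dots,\varphi'_{r-1})$, and so has finitely many intermediate fields. For $j=r$, avoid all of them except $L_i$. We obtain
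\[
L_i=K_i(\varphi'_1,\dots,\varphi'_r)\quad\text{for every } i.
\]
In other words, $\Phi_a$ maps $V_i$ birationally onto the Zariski closure of its image. We can therefore find a Zariski open subset $U_i$ of $V$, Zariski dense in $V_i$ and contained in $V_i\cap(S\setminus Z_A)$, which $\Phi_a$ maps biregularly onto a Zariski locally closed set. Put
\[
S'=Z_A\cup\Bigl(S\cap\bigl(V\setminus\textstyle\bigcup_iU_i\bigr)\Bigr).
\]
Then $S\setminus S'=\bigcup_iU_i$, and $S'$ has all the stated properties.
\end{proof}

Here is the lifting theorem on which our results depend.

\begin{theorem}\label{th-lift}
Let $(Z,\varphi)$ be admissible, and assume that $\Phi^{-1}$ is regulous on $A\times\T^r$. Let $S$ be a closed constructible set with $Z_A\subseteq S\subseteq Z$ and $\dim S_x<r$ for all $x\in X\setminus A$. Then $\Phi^{-1}$ can be approximated in the $\C^k$ topology by parametrizations $\theta$ such that $\theta^{-1}(S)$ is constructible and $\theta$ is formally regulous along it.
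\end{theorem}

\begin{proof}
We use induction on $\dim(S\setminus Z_A)$, for all maps $\varphi$ at once. If $S=Z_A$, take $\theta=\Phi^{-1}$ and use Lemma~\ref{lem-par}.

Otherwise choose $a$ and $S'$ as in Lemma~\ref{lem-generic}, with $\Phi_a^{-1}$ close to $\Phi^{-1}$. These two maps agree on $A\times\T^r$, so the induction hypothesis applies to $(Z,\varphi_a)$ and $S'$. It gives a parametrization $\theta'$ of $(Z,\varphi_a)$ close to $\Phi_a^{-1}$. Write $\Phi_a\circ\theta'=(\pr,\psi')$. The closed set
\[
\Sigma=\theta'^{-1}(S)=\theta'^{-1}(S')\cup(\pr,\psi')^{-1}\bigl(\Phi_a(S\setminus S')\bigr)
\]
is constructible. The continuous map $\theta'=\Phi_a^{-1}\circ(\pr,\psi')$ is regulous on each of the two parts, hence on $\Sigma$. By Lemma~\ref{lem-par}, it is formally regulous along $\Sigma$.

It remains to return from $\varphi_a$ to $\varphi$. Regard $a$ as a map on $Z$. By \eqref{eq-formal}, there is a $k$-regulous map $b\colon X\times\T^r\to\R^r$ which equals $a\circ\theta'$ on $\Sigma$ and is arbitrarily close to it in the $\C^k$ topology. The $k$-regulous map
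\[
\psi=\psi'\cdot\gamma(\delta b)^{-1}
\]
is close to $\varphi\circ\theta'$ and equals it on $\Sigma$. Hence $\theta=\Phi^{-1}\circ(\pr,\psi)$ is close to $\theta'$ and equals it on $\Sigma$. Being close to a diffeomorphism, $\theta$ is a parametrization of $(Z,\varphi)$. Since $\theta$ is bijective and $\theta(\Sigma)=S$, we have $\theta^{-1}(S)=\Sigma$. A last application of Lemma~\ref{lem-par} completes the proof.
\end{proof}

\section{Submanifolds and sections}\label{sec-3}

We need the Nash--Tognoli theorem in the following form.

\begin{theorem}[{\cite[Theorem~2.8.4]{AK2}}]\label{th-AK}
Let $f\colon M\to V$ be a $\C^\infty$ map from a compact $\C^\infty$ manifold without boundary into a nonsingular variety. If the bordism class of $f$ is algebraic, then $f$ can be approximated in the $\C^\infty$ topology by maps $g\circ h$, where $h$ is a $\C^\infty$ diffeomorphism of $M$ onto a nonsingular variety and $g$ is regular.
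\end{theorem}

On compact nonsingular varieties, algebraic homology and cohomology classes are preserved by products and by direct and inverse images under regular maps. The Stiefel--Whitney classes of algebraic vector bundles are algebraic; see \cite{AK2,BCR}. Note also that a compact constructible subset which is a topological manifold has an algebraic fundamental class, since it differs from its Zariski closure by a set of smaller dimension.

The next criterion is known, cf.\ \cite{IS,Be}. We include the short proof.

\begin{lemma}\label{lem-bord}
Let $f\colon M\to V$ be as in Theorem~\ref{th-AK}, with $V$ compact. Its bordism class is algebraic if and only if $f_*(w\frown[M])$ is algebraic for every monomial $w$ in the Stiefel--Whitney classes of $M$.
\end{lemma}

\begin{proof}
These classes are additive bordism invariants, and they are algebraic for regular maps. For the converse, choose maps $g_i\colon N_i\to V$ whose fundamental classes form a basis of $H_*(V)$ extending a basis of the algebraic classes. By resolution of singularities, the latter basis can be represented by regular maps. According to \cite[Section~17]{CF}, we have $[f]=\sum[P_i][g_i]$ for some closed manifolds $P_i$, which may be taken to be nonsingular varieties. Subtract the terms for which $g_{i*}[N_i]$ is algebraic. Suppose that a term with $[P_i]\neq0$ remains, and let $d$ be the largest dimension of $N_i$ in such a term. For $w$ of degree $\dim M-d$, the class associated with the remaining sum is
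\[
\sum_{\dim N_i=d}\langle w(P_i),[P_i]\rangle\,g_{i*}[N_i].
\]
By Thom's theorem, some $w$ makes this class nonzero, hence not algebraic. This contradicts the hypothesis.
\end{proof}

\begin{lemma}\label{lem-poly}
Let $B$ be a compact nonsingular variety and let $C$ be a nonsingular algebraic subset of $B\times\R^q$. Denote by $z$ the variable in $\R^q$, and assume that $|z|<R$ on $C$. Let $P\geq0$ be a polynomial whose zero set in $B\times\R^q$ is $C$, and put $P_m=P\cdot(|z|/2R)^{2m}$.
\begin{conditions}
\item A $\C^1$ function which vanishes on $C$ and is of class $\C^\infty$ near $C$ can be $\C^1$ approximated on compact sets by polynomials vanishing on $C$.
\item The polynomials $P_m$ tend to $0$ in the $\C^1$ topology on $\{|z|\leq R\}$. For any polynomial $Q$, we have $P_m>|Q|$ on $\{|z|\geq3R\}$ when $m$ is large.
\end{conditions}
\end{lemma}

\begin{proof}
For (a), smooth the function away from $C$. Write it as a combination of generators of the ideal of $C$ with $\C^\infty$ coefficients, and approximate the coefficients. Part (b) follows since $P$ is bounded below on $\{|z|\geq3R\}$ by a positive multiple of a negative power of $|z|$, cf.\ \cite[Proposition~2.6.2]{BCR}.
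\end{proof}

We can now prove the theorems of Section~\ref{sec-1}.

\begin{proof}[Proof of Theorem~\ref{th-sub}]
Clearly (a) implies (b). Assume (b), and put $M'=e(M)$. First derivatives of $k$-regulous functions on $X$ are continuous and rational, hence regulous. Therefore the map $\tau\colon M'\to G$ into a Grassmannian which sends a point to its tangent space is regulous. The graph of $(g,\tau)$ is a constructible subset of $X\times Y\times G$ homeomorphic to $M$, so its fundamental class is algebraic. Cap this class with monomials in the Stiefel--Whitney classes of the tautological bundle on $G$, and project to $X\times Y$. Lemma~\ref{lem-bord} then gives (c).

Now assume (c). Since $\dim M<\dim X$, general position provides finitely many embeddings of $M$, close to $i$, whose images have no common point. Join them by a smooth loop of embeddings $i_\lambda$, $\lambda\in\SB^1$, which stays close to $i_1=i$. Then
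\begin{equation}\label{eq-empty}
\bigcap_{\lambda\in\SB^1}i_\lambda(M)=\varnothing.
\end{equation}
Put $B=X\times\SB^1$. The map
\[
M\times\SB^1\to B\times Y,\qquad(m,\lambda)\mapsto(i_\lambda(m),\lambda,f(m))
\]
is homotopic to the product of $(i,f)$ and the identity of $\SB^1$, so its bordism class is algebraic. Apply Theorem~\ref{th-AK}, and take the graph of the resulting regular map. We obtain a compact nonsingular algebraic set $S\subseteq B\times\R^q$ and a regular map $g_0\colon S\to Y\subseteq\R^n$, given by $n$ of the coordinates of $\R^q$. Under a diffeomorphism $S\cong M\times\SB^1$, the pair formed by the projection $S\to B$ and by $g_0$ is close to the displayed map. In particular, the projection embeds $S$ onto a submanifold $\overline S$ of $B$ transverse to $X\times\{1\}$. By \eqref{eq-empty} and compactness, $\overline S$ contains no circle $\{x\}\times\SB^1$.

The set $S$ lies on the graph of a $\C^\infty$ map $H\colon B\to\R^q$. Choose $R>\max|H|$, and use Lemma~\ref{lem-poly} with $C=S$. Approximate $z-H(b)$ on $\{|z|\leq3R\}$ by a polynomial map $E$ vanishing on $S$. For large $m$, the map $E+P_mz$ is $\C^1$ close to $z-H(b)$ on $\{|z|\leq R\}$, and its scalar product with $z$ is positive on $\{|z|\geq R\}$. It therefore has exactly one zero over each point of $B$, and this zero is nondegenerate. Its zero set $Z$ contains $S$. Together with the projection $\varphi$ onto $\SB^1$, it forms an admissible pair with $r=1$. Each $Z_x$ is a connected analytic curve and $S_x$ is a proper analytic subset of it, so $S_x$ is finite.

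Apply Theorem~\ref{th-lift} with $\delta=1$, and put $\theta_1=\theta(\cdot,1)\colon X\to Z$. The set $M'=\theta_1^{-1}(S)$ is constructible, and $\theta_1$ is formally regulous along it. The map $\Phi\circ\theta_1$ is $\C^k$ close to $x\mapsto(x,1)$, hence transverse to $\overline S$. By the implicit function theorem, $M'$ is the image of a $\C^k$ embedding $e$ close to $i$. Moreover, for $g=g_0\circ\theta_1|_{M'}$, the map $g\circ e$ is close to $f$. By \eqref{eq-formal}, $g$ extends to a $k$-regulous map $X\to\R^n$.

Finally, let $Q_j$ be generators of the ideal of $S$, and let $\eta$ be an equation of $M'$. The functions $Q_j\circ\theta_1$ vanish on $M'$, and their differentials span its conormal spaces, by transversality. They are congruent modulo $\eta^2\C^k(X)$ to $k$-regulous functions, which have the same two properties. These functions, together with $\eta$, show that $M'$ is a $k$-regulous submanifold. Thus (a) holds.
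\end{proof}

\begin{proof}[Proof of Theorem~\ref{th-contact}]
We prove more precisely that $t$ can be chosen formally regulous along $A\cup t^{-1}(D)$. There are three steps. The first two are a relative version of Tognoli's construction.

\smallskip
\emph{Step 1. Equations for two sections.} For a monomial $w$ in the Stiefel--Whitney classes of $X$, the class
\[
s_*(w\frown[X])=\pi^*w\frown s_*[X]
\]
is algebraic. Apply Lemma~\ref{lem-bord} and Theorem~\ref{th-AK} to a $\C^\infty$ approximation of $s$. We get a compact nonsingular algebraic set $N\subseteq\R^q$ and a regular map $g\colon N\to Y$ such that $\pi\circ g$ is a diffeomorphism and the section $s_0=g\circ(\pi\circ g)^{-1}$ is close to $s$. Put $v_0=(\pi\circ g)^{-1}\colon X\to\R^q$.

Let $W=Y\times\R^q\times\R$, with coordinates $(y,v,\tau)$, and let $W^\circ=Y^\circ\times\R^q\times\R$. Both are fibered over $X$ by $\pi$. Consider the sections
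\[
\sigma_0=(s_0,v_0,0),\qquad\sigma_1=(s,0,1).
\]
The image $C$ of $\sigma_0$ is a compact nonsingular algebraic set. Since $s_0$ is close to $s$, there is a $\C^k$ family $(s_\tau,v_\tau)$, $\tau\in\R$, of sections of $Y^\circ\times\R^q$, equal to $(s_0,v_0)$ for $\tau\leq1/3$ and to $(s,0)$ for $\tau\geq2/3$. Put $r=n+q+1$ and define $E=(E_1,E_2,E_3)\colon W\to\R^r$ by
\[
E_1=y-s_\tau(\pi(y)),\qquad E_2=v-v_\tau(\pi(y)),\qquad
E_3=\tau(\tau-1)+\Lambda\bigl(|E_1|^2+|E_2|^2\bigr).
\]
For $p\in W^\circ$, let $\Pi_p$ be the orthogonal projection of $\R^r$ onto the tangent space at $p$ to the fiber of $W^\circ$. It depends regularly on $p$, and it does not change the last $q+1$ coordinates.

If the constant $\Lambda$ is large, then the compact set $K=\{E_3\leq1\}$ lies in $W^\circ$. On $K$, the point $y$ is so close to $s_\tau(\pi(y))$ in their common fiber that $E_1$ is orthogonal to this fiber at $y$ only when $E_1=0$. Consequently, the vector field $p\mapsto\Pi_pE(p)$ has exactly two zeros on each fiber $W^\circ_x$, namely $\sigma_0(x)$ and $\sigma_1(x)$. Both are nondegenerate.

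\smallskip
\emph{Step 2. Algebraic equations with a parameter.} Apply Lemma~\ref{lem-poly} with $B=Y$ and $z=(v,\tau)$, choosing $R$ so that $|z|<R$ on $K$. Put $\kappa=P/(1+P)$. Approximate $E$ on $\{|z|\leq3R\}$, and add $P_m$ to the last component. This gives a polynomial map $E'$ which vanishes on $C$, is arbitrarily $\C^1$ close to $E$ on $K$, and satisfies $E'_3>1/2$ outside $K$.

Nondegenerate zeros are stable. Hence there is $\varepsilon\in(0,1/2)$, the same for all sufficiently close $E'$, with the following property. For $x\in X$ and $u\in\R^r$ with $|u|<\varepsilon$, the equation
\begin{equation}\label{eq-H}
\Pi_p\bigl(E'(p)-\kappa(p)u\bigr)=0,\qquad p\in W^\circ_x,
\end{equation}
has exactly two solutions, both nondegenerate. One of them is $\sigma_0(x)$. Denote the other by $H(x,u)$. The map $H$ is semialgebraic and of class $\C^\infty$. Since $\kappa>0$ outside $C$, differentiating \eqref{eq-H} shows that $H(x,\cdot)$ is a submersion into $W^\circ_x$.

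Put $u_0=(E'/\kappa)\circ\sigma_1$. We may assume that $|u_0|<\varepsilon/2$, and then
\[
H(x,u_0(x))=\sigma_1(x).
\]
By hypothesis, $\sigma_1$ is congruent modulo $\delta$ to a $k$-regulous map $\widetilde\sigma\colon X\to\R^r$. By the Weierstrass theorem, $\widetilde\sigma$ can be taken $\C^k$ close to $\sigma_1$. Then $c=(E'/\kappa)\circ\widetilde\sigma$ is $k$-regulous, close to $u_0$, and congruent to $u_0$ modulo $\delta$.

\smallskip
\emph{Step 3. Lifting.} For a small $\varepsilon'>0$, define
\begin{gather*}
u(x,\lambda)=c(x)+\varepsilon'\delta(x)(\operatorname{Im}\lambda_1,\dots,\operatorname{Im}\lambda_r),\\
Z=\bigl\{(x,\lambda,H(x,u(x,\lambda)))\bigm| x\in X,\ \lambda\in\T^r\bigr\}\subseteq X\times\T^r\times W.
\end{gather*}
The set $Z$ is the graph of a $\C^k$ map. It is constructible, being the set of solutions of \eqref{eq-H} with $u=u(x,\lambda)$ and $p\notin C$. Let $\varphi$ be the projection onto $\T^r$. Condition (A1) is clear. For (A2), take generators of the ideals of $\T^r$ and $W$, together with the equations $\pi(y)=x$ and \eqref{eq-H}, cleared of denominators that do not vanish on $W^\circ$. These are polynomials in $(\lambda,p)$ over $\RC^k(X)$, and the condition on the kernel follows from nondegeneracy. Thus $(Z,\varphi)$ is admissible. For $x\in A$, we have $u(x,\lambda)=u_0(x)$ and so $\Phi^{-1}(x,\lambda)=(x,\lambda,\widetilde\sigma(x))$. Hence $\Phi^{-1}$ is regulous on $A\times\T^r$.

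Let $S$ be the union of $Z_A$ and the set of points of $Z$ with $y\in D$. For $x\notin A$, the projection $Z_x\to Y^\circ_x$ is a submersion wherever all $\operatorname{Re}\lambda_j$ are nonzero. Since $D$ is thin, we get $\dim S_x<r$.

Let $\theta$ be given by Theorem~\ref{th-lift}, with $\Phi\circ\theta=(\pr,\psi)$. Define $t(x)$ to be the $Y$-component of $\theta(x,1)$. The set $A\cup t^{-1}(D)$ is the inverse image of $S$ under $\theta(\cdot,1)$. It is therefore constructible, and $t$ is formally regulous along it. The sections $t$ and $s$ are the $Y$-components of $H(x,u_1(x))$ and $H(x,u_0(x))$, where $u_1(x)=u(x,\psi(x,1))$. The map $u_1$ is congruent to $u_0$ modulo $\delta$. It is $\C^k$ close to $u_0$, because $\psi(\cdot,1)$ is close to $1$. Since $H$ is of class $\C^\infty$, the section $t$ is $\C^k$ close to $s$, and $t\equiv s\pmod\delta$ by Hadamard's lemma.
\end{proof}

It remains to approximate the section away from $D$. As in the proof of birational invariance over curves in \cite{BW}, this has to be done with a high order of contact along the exceptional set.

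\begin{proof}[Proof of Theorem~\ref{th-tight}]
Clearly (a) implies (b). The graph of a regulous map $X\to Y$ is constructible and homeomorphic to $X$, so (b) implies (c).

Assume (c), and let $D$, $O$, $\iota$, $\rho$ be as in the definition of retract rationality. Let $t$ be the section constructed in the preceding proof. It is formally regulous along $\Sigma=A\cup t^{-1}(D)$. Let $\eta$ be an equation of $\Sigma$.

Write $\iota=(\pi,a/b)$, where $a$ is a polynomial map and $b$ is a polynomial without zeros on $Y\setminus D$. Write $\rho=P/Q$, where $P$ is a polynomial map on $X\times\R^p$ and $Q$ is a polynomial whose zero set is the complement of $O$. For an integer $d$ greater than their degrees, put
\[
\widehat P(x,\alpha,\beta)=\beta^dP(x,\alpha/\beta),\qquad
\widehat Q(x,\alpha,\beta)=\beta^dQ(x,\alpha/\beta).
\]
These are polynomials, and $\widehat Q\neq0$ exactly when $\beta\neq0$ and $(x,\alpha/\beta)\in O$.

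The map $h=(a\circ t,b\circ t)$ is formally regulous along $\Sigma$. Outside $\Sigma$, the function $q(x)=\widehat Q(x,h(x))$ has no zero, and $\widehat P(x,h(x))=q(x)t(x)$. By (L2), we can choose $m$ so that
\[
\chi=\frac{\eta^m}{\delta q}
\]
extends by zero to a $\C^k$ function on $X$. Take a $k$-regulous map $h'=h+\eta^mu$, with $u$ small in the $\C^k$ topology. Outside $\Sigma$ we have
\[
\widehat Q(x,h')=q+\eta^mv,\qquad\widehat P(x,h')=qt+\eta^mv',
\]
where $v$ and $v'$ are $\C^k$ small on all of $X$. Define
\[
t'=t+\frac{\delta\chi\,(v'-vt)}{1+\delta\chi v}.
\]
This map is of class $\C^k$, close to $t$, and congruent to $t$ modulo $\delta$. On $\Sigma$ it equals $t$, which is regulous there. Outside $\Sigma$ we have $\widehat Q(x,h')=q(1+\delta\chi v)\neq0$. Writing $h'=(\alpha',\beta')$, we get
\[
t'(x)=\frac{\widehat P(x,h'(x))}{\widehat Q(x,h'(x))}=\rho\bigl(x,\alpha'(x)/\beta'(x)\bigr)
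\quad\text{for } x\in X\setminus\Sigma.
\]
Therefore $t'$ is a $k$-regulous section of $\pi$, and (a) holds.
\end{proof}

\section{Vector bundles and examples}\label{sec-4}

In this last section we return to the setting of \cite{KK2}, and then test the hypotheses of Theorem~\ref{th-tight}. Let $\F$ be $\R$, $\CB$ or $\HB$, and let $d(\F)=\dim_\R\F$. A topological $\F$-vector bundle of constant rank admits a stratified-algebraic structure exactly when it is classified by a regulous map into a Grassmannian, cf.\ \cite{KK1}.

\begin{corollary}\label{cor-bundle}
Let $\xi$ be a topological $\F$-vector bundle of constant rank on a compact nonsingular real algebraic variety $X$. The following conditions are equivalent:
\begin{conditions}
\item The bundle $\xi$ is classified by a $k$-regulous map.
\item The bundle $\xi$ admits a stratified-algebraic structure.
\item The Stiefel--Whitney classes of the underlying real bundle $\xi_\R$ are algebraic.
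\end{conditions}
\end{corollary}

\begin{proof}
Let $f\colon X\to G$ be any map into an $\F$-Grassmannian classifying $\xi$. The variety $G$ is rational. Its cohomology ring is generated by the Stiefel--Whitney classes of the tautological bundle, so it consists of algebraic classes. If $(e_i)$ and $(e_i^\vee)$ are dual bases of $H^*(G)$, then the graph of $f$ is Poincar\'e dual to $\sum f^*e_i\times e_i^\vee$. This class is algebraic if and only if all $f^*e_i$ are algebraic, that is, if and only if (c) holds. Apply Corollary~\ref{cor-maps}.
\end{proof}

For a compact variety $X$, the group $\Gamma_\F(X)$ of \cite{KK2} is defined as follows. Take the subgroup of the Grothendieck group of topological $\F$-vector bundles generated by the bundles whose rank function has constructible level sets. Divide it by the subgroup generated by the stratified-algebraic bundles. We obtain the bound conjectured by Kucharz \cite{K1}, which is proved in \cite{KK2} for $\dim X\leq7$.

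\begin{corollary}
Let $X$ be a compact real algebraic variety, possibly singular. If $a$ is a nonnegative integer with $2^ad(\F)\geq\dim X$, then $2^a\Gamma_\F(X)=0$.
\end{corollary}

\begin{proof}
By \cite[Proposition~1.2]{KK2}, it is enough to show that the sum of $2^a$ copies of a bundle $\xi$ of constant rank admits a stratified-algebraic structure. By \cite[Theorem~5.4]{KK1}, this can be checked on resolutions of the members of a filtration of $X$ by Zariski closed subvarieties. We may thus assume that $X$ is nonsingular. The components of $w(\xi_\R)^{2^a}$ have degrees divisible by $2^ad(\F)$. Apart from $1$, they are therefore zero or dual to finite sets of points. Apply Corollary~\ref{cor-bundle}.
\end{proof}

\begin{example}
Let $X=\SB^1\times\SB^1$ and $A=\SB^1\times\{1\}$. Define $h\colon\SB^1\to\R$ by $h(x)^3+h(x)=\operatorname{Re}x$. This function has degree $3$ over $\R(\SB^1)$, so it is not regulous. Let $Y$ be the blowup of $X\times\PB^1(\R)$ along the curve $\{(x,1,h(x))\}$. Over $X\setminus A$, the projection $Y\to X$ is a product with fiber $\PB^1(\R)$. The graph of $(x,x')\mapsto h(x)$ lifts to a $\C^\infty$ section $s$ whose image is Zariski closed, so $s_*[X]$ is algebraic. This image misses the strict transform of $A\times\PB^1(\R)$. The same is true of every section close to $s$, and such a section must induce $h$ over $A$. Thus $s$ is not even a uniform limit of regulous sections.
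\end{example}

\begin{example}
Let $V\subseteq\PB^4(\R)$ be a very general real cubic threefold isotopic to a hyperplane, and let $f\colon\PB^3(\R)\to V$ be a diffeomorphism. The cohomology of $\PB^3(\R)\times V$ is generated by hyperplane classes, so the class of the graph of $f$ is algebraic. A regulous map homotopic to $f$ would give a dominant rational map $\PB^3_\CB\dashrightarrow V_\CB$ of odd degree, because nonreal preimages of a real point come in pairs. Since $V_\CB$ also has a unirational parametrization of degree $2$, its diagonal would admit an integral decomposition. This is impossible for a very general cubic threefold, by a theorem of Engel, de Gaay Fortman and Schreieder \cite{EGS}. Hence Theorem~\ref{th-tight} fails for unirational fibers, although Theorems~\ref{th-sub} and~\ref{th-contact} apply to them.
\end{example}

\end{document}
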